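\documentclass[11pt]{article}
\usepackage[letterpaper,margin=0.9in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\OO}{\mathcal O}
\newcommand{\Nm}{\mathrm N}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fr}{\mathfrak r}
\newcommand{\fs}{\mathfrak s}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fw}{\mathfrak w}
\DeclareMathOperator{\sg}{sg}
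\DeclareMathOperator{\Tr}{Tr}
\allowdisplaybreaks
\title{The optimal Furstenberg--S\'ark\"ozy exponent\\ in totally real fields of large degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We determine the exponent in the Furstenberg--S\'ark\"ozy problem for a large class of polynomials over number fields. Let $K$ be totally real of degree $d$, and let $h\in\OO_K[y]$ be an intersective polynomial of even degree $k$ without repeated roots, such as $y^2+y$. Let $D(h,N)$ be the largest size of a set of integers of $K$, with all conjugates in $[-N,N]$, in which no nonzero difference is a value of $h$. If $d$ is large enough in terms of $k$ alone, we prove that
\[
N^{d-1}\ll D(h,N)\ll N^{d-1}(\log N)^C.
\]
Thus a hyperplane is extremal up to logarithms. For odd $k\ge3$ we prove instead that $D(h,N)\ll N^{(1-c)d}$, where $c>0$ depends only on $k$. The proof adapts the reflection-positive method of OpenAI and is self-contained apart from standard tools.
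\end{abstract}

\tableofcontents

\section{Introduction}
For a totally real field $K$ of degree $d$ with ring of integers $\OO$, and a polynomial $h\in\OO[y]$ of degree $k\ge2$, put
\[
D(h,N):=\max\bigl\{|A|:\ A\subseteq\OO\cap[-N,N]^d,\ (A-A)\cap h(\OO)\subseteq\{0\}\bigr\},
\]
where $K$ is placed in $\R^d$ by its real embeddings. The trivial bound is $O(N^d)$, and a greedy choice gives $D(h,N)\gg N^{(1-1/k)d}$. We call $h$ \emph{intersective} if it has a root in every completion $\OO_\fp$. This is necessary for $D(h,N)=o(N^d)$.

Over $\Z$, Furstenberg~\cite{Fur} and S\'ark\"ozy~\cite{Sar} proved that $D(y^2,N)=o(N)$. Green and Sawhney~\cite{GS} saved a factor $\exp(c\sqrt{\log N})$, and Fan and Lott~\cite{FL} a factor $\exp(c\sqrt{\log N\log\log N})$. Two preprints of OpenAI~\cite{OA1,OA2} give
\[
D(h,N)\ll N^{1-c_k}
\]
for squares and then for all intersective $h\in\Z[y]$, with a very small $c_k>0$. For cubes, Fan, Lott, Magyar, Matolcsi and Ruzsa~\cite{Cubes} obtain the exponent $59/60+\varepsilon$. These bounds are far from the known constructions. For squares, for instance, Krachun~\cite{Kra} attains the exponent $0.7527\ldots$.

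Over number fields, Bergelson and Robertson~\cite{BR} showed that $D(h,N)=o(N^d)$ for intersective $h$. Pandey and Saha~\cite{PS} proved
\[
D(h,N)\ll N^d(\log\log N)^{-1/(2^{k-1}+1)}.
\]
If $h$ is already intersective over $\Z$, then applying~\cite{OA2} to cosets of $\Z$ gives $N^{d-c_k}$. In the other direction, Pohoata~\cite{Poh} observed that the integers of trace zero have no nonzero square difference, so that $D(y^2,N)\gg N^{d-1}$. This was a key step in his solution of the minimal distance problem. The construction extends to every polynomial of even degree.

\begin{proposition}\label{prop:lower}
If $k$ is even, then $D(h,N)\gg N^{d-1}$.
\end{proposition}

We show that nothing substantially better exists when $d$ is large. Call $h$ \emph{simply intersective} if it has a simple root in every $\OO_\fp$. This includes every intersective polynomial without repeated roots, such as $y^2+y$ and $y^k-1$.

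\begin{theorem}\label{thm:even}
For each even $k\ge2$ there is $c=c(k)>0$ with the following property. If $K$ is totally real of degree $d$ and $h\in\OO[y]$ is simply intersective of degree $k$, then for $N\ge2$,
\[
D(h,N)\ll\bigl(N^{d-1}+N^{(1-c)d}\bigr)(\log N)^C,
\]
where $C$ and the implied constant depend on $K$ and $h$.
\end{theorem}

\begin{corollary}
If in addition $d\ge1/c(k)$, then
\[
N^{d-1}\ll D(h,N)\ll N^{d-1}(\log N)^C.
\]
\end{corollary}

No assumption is made on the discriminant of $K$ or on how small primes split. In odd degree the hyperplane is no longer an obstruction, and the saving is proportional to $d$.

\begin{theorem}\label{thm:odd}
For each odd $k\ge3$ there is $c=c(k)>0$ such that $D(h,N)\ll N^{(1-c)d}$ for every totally real $K$ of degree $d$ and every simply intersective $h\in\OO[y]$ of degree $k$.
\end{theorem}

Our framework comes from~\cite{OA1,OA2}. We take from those papers the reflection-positive functional of a Fourier lift, its construction by marked blocks, and a signed kernel realizing its pair distribution. We give a smaller version of that construction, with $6^6$ vertices, and prove everything we need. We also use the device, developed for squares by Fan and Lott~\cite{FL}, of putting extra mass on multiples of each prime to dominate error terms, and producing all of these masses at once with signed weights.

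Three further points lead to the exact exponent. Our constraints form a strongly connected graph, which lets us imitate the chain-covering bound for antichains with no loss in the exponent. The arithmetic errors save a power of the \emph{volume} that is independent of $K$. Finally, all errors are linear in $|A|$, so they can be summed over small cubes in which $A$ is sparse.

\begin{remark}
The value of $c(k)$ is extremely small, and we do not know whether the logarithms are needed. The simple root is used to dispose of finitely many small primes by one congruence condition. In particular, our upper bounds do not cover $h(y)=y^2$.
\end{remark}

\section{AI disclosure}
This manuscript, including its proofs, was produced by a large language model. It has not been refereed or formally verified.

\section{Notation and conventions}
\begin{itemize}[leftmargin=*]
\item Products in $\R^d$ are taken coordinatewise. We write $|x|=\max_i|x_i|$ and $x\cdot y=\sum_ix_iy_i$, so $x\cdot y=\Tr(xy)$ on $K$. A \emph{cube of side $T$} is a translate of $[0,T)^d$. We put $e(t)=e^{2\pi it}$.

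\item The conjugates of $h$ are $h_1,\dots,h_d\in\R[y]$. The leading coefficient of $h$ is $a_k$, and $s_i\in\{\pm1\}$ is the sign of its $i$th conjugate.

\item An ideal $\fa$ has norm $\Nm\fa$ and $\omega(\fa)$ distinct prime factors. The different is $\fd$, so the lattice dual to $\fa$ is $(\fa\fd)^{-1}$. Nonzero elements of a fractional ideal $\fa$ satisfy $\prod_i|x_i|\ge\Nm\fa$. Hence an axis-parallel box of volume $X$ contains $O(1+X/\Nm\fa)$ points of $\fa$.

\item We write $\F_\fp=\OO/\fp$, and $q=\Nm\fp$ when $\fp$ is understood. The characters of $\widehat\OO=\prod_\fp\OO_\fp$ extend the maps $x\mapsto e(\xi\cdot x)$ with $\xi\in K/\fd^{-1}$. The conductor of such a character is $\fq(\xi)=\{z\in\OO:z\xi\in\fd^{-1}\}$.

\item Averages $\E$ and norms $\|\cdot\|_p$ refer to uniform probability measure unless stated otherwise.

\item We fix the following constants, which depend only on $k$:
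\[
n=6^6,\qquad \sigma=2^{-k-3},\qquad \gamma=\frac1{5k2^{k+2}},\qquad
\beta=\frac{\gamma\sigma}{8n},\qquad c=\frac{\beta}{40n^2}.
\]

\item Implied constants, and the meaning of ``large'', may depend on $K$, $h$, a fixed moment order, and an arbitrarily small $\varepsilon>0$.
\end{itemize}

\section{Motivating the seminorm}
Suppose that $k$ is even and that all $s_i=1$. Over the reals, the large values of $h$ fill out the positive orthant, so a set avoiding them resembles an antichain. Divide a cube into $M^d$ cells. These are covered by $dM^{d-1}$ diagonal chains, and an antichain meets only boundedly many cells of each chain. This explains the exponent $d-1$.

The difficulty is that two comparable cells can both contain many points of $A$, if these points lie in incompatible residue classes. We will measure cells by a seminorm which sees the residue classes.

We first remove the small primes. The derivative $h'$ is coprime in $K[y]$ to the product of the irreducible factors that occur once in $h$. So for all but finitely many $\fp$, a simple root in $\OO_\fp$ remains simple modulo $\fp$. Let $S$ be a finite set of primes containing these exceptions, the divisors of $k!a_k$, and all primes of norm at most a large constant $q_0$. For $\fp\notin S$, put
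\[
\mathcal R_\fp=\{h(y):y\in\F_\fp,\ h'(y)\ne0\},\qquad\text{so that }0\in\mathcal R_\fp.
\]
By Hensel's lemma there is an ideal $\fw$, composed of primes in $S$, with the following property. For each $\fp\in S$, the polynomial $h$ carries uniform measure on some ball in $\OO_\fp$ to uniform measure on $\fw\OO_\fp$.

Call a finite set $B$ \emph{free} if $B\subseteq\fw$ and $B-B$ contains no nonzero value of $h$. By the pigeonhole principle and translation, it suffices to bound a free set $A\subseteq[0,T_*)^d$, where $T_*\asymp N$ is a large power of $2$.

Let $G=\prod_{\fp\notin S}\F_\fp$. All our functions on $G$ depend on finitely many coordinates. A character $\chi$ of $G$ has a squarefree conductor, whose norm we denote by $|\chi|$. For finite $B\subseteq\OO$, define the \emph{lift}
\[
f_{B,Q}=\sum_{|\chi|\le Q}\widehat B(\chi)\chi,\qquad \widehat B(\chi)=\sum_{x\in B}\overline{\chi(x)}.
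\]
It is real, it is additive in $B$, and its mean is $|B|$. For a finite set $V$ and a measure $\lambda$ on $G^V$, write
\[
Z_\lambda\bigl((f_v)_{v\in V}\bigr)=\int\prod_{v\in V}f_v(x_v)\,d\lambda(x),
\]
and write $Z_\lambda(f)$ when every $f_v$ equals $f$. We need one measure which gives a seminorm, and a nearby one which forces many differences to be local values of $h$.

\begin{proposition}\label{prop:seminorm}
If $q_0$ is large enough, there are a strongly connected directed graph on a set $V$ of size $n$, and probability measures $\mu=\bigotimes\mu_\fp$ and $\nu=\bigotimes\nu_\fp$ on $G^V$, invariant under simultaneous translation of all $x_v$, with the following properties for real functions on $G$.
\begin{enumerate}[label=(\roman*)]
\item $\|f\|_*:=Z_\mu(f)^{1/n}$ is a seminorm, and $|\E f|\le\|f\|_*\le\|f\|_n$.
\item $\|f\|_*^n\le2Z_\nu(f)$ and $|Z_\nu((f_v))|\le\frac32\prod_v\|f_v\|_*$.
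\item If $g$ involves only characters with $|\chi|>Q$, then $\|g\|_*^n\le Q^{-1/10}\|g\|_2\|g\|_{2n-2}^{n-1}$.
\item For each arc $u\to v$, the law $\pi_\fp$ of $x_v-x_u$ under $\nu_\fp$ is supported on $\mathcal R_\fp$. Its nontrivial Fourier coefficients have modulus at most $q^{-1/10}$.
\end{enumerate}
\end{proposition}

The next proposition shows that the cutoff $Q$ matters little.

\begin{proposition}\label{prop:lifts}
Let $B\subseteq\OO$ lie in a cube of large side $T$, and let $1\le Q\le Q'\le T^{d/4}$. Then $\|f_{B,Q}\|_2^2\ll|B|T^d$, and
\[
\|f_{B,Q}\|_*^n\ll|B|T^{d(n-1)+\varepsilon},\qquad
\|f_{B,Q'}-f_{B,Q}\|_*^n\ll Q^{-1/10}|B|T^{d(n-1)+\varepsilon}.
\]
\end{proposition}

The absence of polynomial differences enters through the third proposition. Put
\[
\mathcal D=\begin{cases}\{x\in\R^d:\frac12\le s_ix_i\le2\text{ for all }i\},&k\text{ even},\\ [-2,2]^d,&k\text{ odd},\end{cases}
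\qquad Q(T)=T^{\beta d}.
\]

\begin{proposition}\label{prop:cancel}
Let $B$ be a free set in a cube of large side $T$, let $Q=Q(T)$, and let $B_w\subseteq B$ for $w\in V$. Suppose that $B_v-B_u\subseteq U\mathcal D$ for some arc $u\to v$ and some $U\in[T^{1/2},T]$. Then
\[
\bigl|Z_\nu\bigl((f_{B_w,Q})_{w\in V}\bigr)\bigr|\ll|B|T^{d(n-1)}Q^{-1/(20n)}.
\]
\end{proposition}

\begin{proof}[Proof of Theorems~\ref{thm:even} and~\ref{thm:odd} assuming Propositions~\ref{prop:seminorm}--\ref{prop:cancel}]
If $k$ is odd, take $U=T=T_*$ and all $B_w=A$. Then
\[
|A|^n\le2Z_\nu(f_{A,Q})\ll|A|T^{d(n-1)}Q^{-1/(20n)},
\]
which gives $|A|\ll N^{(1-c)d}$.

Now let $k$ be even. For each power of two $T\le T_*$, define
\[
\mathcal E(T)=T^{-(d-1)(n-1)}\sum_{\mathcal C}\|f_{A\cap\mathcal C,Q(T)}\|_*^n,
\]
where $\mathcal C$ runs over the dyadic cubes of side $T$. Suppose that $T$ is large, and let $M$ be the largest power of two not exceeding $T^c$. Put $T'=T/M$ and $Q=Q(T)$. We claim that
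\begin{equation}\label{eq:recursion}
\mathcal E(T)\ll\mathcal E(T')+|A|T^{(n-1)(1-cd)}.
\end{equation}

Divide a cube $\mathcal C$ into $M^d$ cells of side $T'$. Partition these into at most $dM^{d-1}$ chains, where each cell of a chain is the translate of the previous one by $T'(s_1,\dots,s_d)$. Fix a chain, let $B_1,B_2,\dots$ be the intersections of $A$ with its cells, and put $B=\bigcup_iB_i$ and $f_i=f_{B_i,Q}$. Then
\[
\|f_{B,Q}\|_*^n\le2Z_\nu\Bigl(\sum_if_i\Bigr)=2\sum_{i(\cdot)}Z_\nu\bigl((f_{i(v)})_{v\in V}\bigr),
\]
where the last sum has at most $M^n$ terms.

If some arc $u\to v$ has $i(v)\ge i(u)+2$, then Proposition~\ref{prop:cancel} applies with $U=(i(v)-i(u))T'$. Otherwise, strong connectivity shows that any two values of $i(\cdot)$ differ by at most $n$. Each index occurs in only $O(1)$ terms of this second kind, so Proposition~\ref{prop:seminorm}(ii) gives
\[
\|f_{B,Q}\|_*^n\ll\sum_i\|f_i\|_*^n+M^n|B|T^{d(n-1)}Q^{-1/(20n)}.
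\]
We combine the chains in $\mathcal C$ by the triangle inequality and H\"older's inequality, which costs a factor $O(M^{(d-1)(n-1)})$. Summing over $\mathcal C$, we obtain
\[
\mathcal E(T)\ll(T')^{-(d-1)(n-1)}\sum_{\mathcal C'}\|f_{A\cap\mathcal C',Q}\|_*^n+|A|M^{dn}T^{n-1}Q^{-1/(20n)},
\]
where $\mathcal C'$ runs over the dyadic cubes of side $T'$. By Proposition~\ref{prop:lifts}, the first term is
\[
\ll\mathcal E(T')+|A|T^{n-1+\varepsilon}Q^{-1/20}.
\]
Since $M^{dn}\le T^{cdn}=Q^{1/(40n)}$, this proves~\eqref{eq:recursion}.

Starting from $T_*$, we reach a bounded value of $T$ after $O(\log\log N)$ applications of~\eqref{eq:recursion}. For bounded $T$ we have $\mathcal E(T)\ll|A|$ trivially. Hence, by Proposition~\ref{prop:seminorm}(i),
\[
\frac{|A|^n}{N^{(d-1)(n-1)}}\ll\mathcal E(T_*)\ll(\log N)^{O(1)}|A|\bigl(1+N^{(n-1)(1-cd)}\bigr).
\]
Dividing by $|A|$ and taking $(n-1)$th roots completes the proof.
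\end{proof}

\section{Constructing the local measures}
We prove Proposition~\ref{prop:seminorm}. Let $V=(\Z/6\Z)^6$. A \emph{mirror} is given by an index $j\le6$ and a set $I=\{i,i+1,i+2\}\subseteq\Z/6\Z$. Its reflection $\theta$ replaces $v_j$ by $2i-1-v_j$, and so exchanges $V_+=\{v:v_j\in I\}$ with its complement. A measure $\lambda$ on $X^V$ is \emph{reflection positive} if, for every mirror, it is invariant under $\theta$ and
\[
\mathcal Q_\lambda(F):=\int F\bigl((x_v)_{v\in V_+}\bigr)F\bigl((x_{\theta v})_{v\in V_+}\bigr)\,d\lambda\ge0
\]
for all real $F$. Sums and tensor products preserve this property. The following is the chessboard estimate; compare~\cite{FILS,CL}.

\begin{lemma}\label{lem:chess}
If $\lambda$ is reflection positive, then $Z_\lambda(f)\ge0$ and $|Z_\lambda((f_v))|\le\prod_vZ_\lambda(f_v)^{1/n}$. Consequently $Z_\lambda(\cdot)^{1/n}$ is a seminorm.
\end{lemma}

\begin{proof}
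The first claim is immediate. For the second, it is enough by scaling and a limit to show that $|Z_\lambda((f_v))|\le1$ when every $Z_\lambda(f_v)\le1$. Among all ways of placing these functions on $V$, with repetition allowed, choose one that maximizes $|Z_\lambda|$. By Cauchy--Schwarz, keeping one half and reflecting it onto the other gives another maximizer. On $\Z/6\Z$, keeping in turn $\{0,1,2\}$, $\{4,5,0\}$ and $\{0,1,2\}$ gives
\[
(a,b,c,*,*,*)\mapsto(a,b,c,c,b,a)\mapsto(a,a,a,b,b,a)\mapsto(a,a,a,a,a,a).
\]
Doing this in each coordinate produces a constant maximizer, so the maximum is at most $1$. The triangle inequality follows by expanding $Z_\lambda(f+g)$.
\end{proof}

On $\Z/6\Z$, let $r(a)=a+2$ for even $a$ and $r(a)=a-2$ for odd $a$. This map has order $3$ and commutes with our reflections. Put
\[
\sg(a,b)=1_{b=r(a)}-1_{a=r(b)},\qquad
u\to v\iff\sum_{j=1}^6\sg(u_j,v_j)\ge5.
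\]
This graph on $V$ is strongly connected. Indeed, apply $r$ three times in every coordinate, except that at the last step coordinate $j$ moves to any residue of the opposite parity. This path changes only coordinate $j$, and such changes connect $V$.

Let $\ell:\Z/6\Z\to\{0,1,2\}$ be a random labelling with probability proportional to
\[
\exp\Bigl(2\sum_{a=0}^51_{\ell(a)=\ell(a+1)}+\sum_{a=0}^21_{\ell(a)=\ell(a+3)}\Bigr).
\]
Its law is invariant under the dihedral group. For every $I$ as above and every real function $\varphi$ of the labels on $I$, we claim that
\begin{equation}\label{eq:strict}
\E_\ell\,\varphi(\ell|_I)\varphi\bigl((\ell\circ\theta)|_I\bigr)\gg\max|\varphi|^2.
\end{equation}
To see this, take $I=\{0,1,2\}$, and put $\alpha_i=\ell(i)$ and $\alpha_i'=\ell(5-i)$. The terms coupling the two halves form the matrix
\[
\exp\Bigl(\sum_{i=0}^21_{\alpha_i=\alpha'_i}\Bigr)\exp\bigl(\langle\mathbf e_{\alpha_0}+\mathbf e_{\alpha_2},\mathbf e_{\alpha'_0}+\mathbf e_{\alpha'_2}\rangle\bigr),
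\]
where $\mathbf e_0,\mathbf e_1,\mathbf e_2$ are orthonormal. The first factor is positive definite, and the second is positive semidefinite with positive diagonal. Their entrywise product is therefore positive definite. The other terms multiply it on both sides by one positive diagonal matrix, which proves~\eqref{eq:strict}.

Now fix $\fp\notin S$, and set
\[
\kappa(z)=\#\{y\in\F_\fp:h(y)=z,\ h'(y)\ne0\}.
\]
Then $0\le\kappa\le k$. By Weil's bound~\cite{Weil}, $|\sum_y\chi(h(y))|\le(k-1)\sqrt q$ for nontrivial $\chi$, so all Fourier coefficients of $\kappa-1$ are $O(q^{-1/2})$. Suppose that two disjoint vertex sets $X,Y$ of bounded size are joined by arcs, with at most one arc on each pair. Then
\begin{equation}\label{eq:count}
\E\,F(z|_X)F'(z|_Y)\prod_{u\to v}\kappa(z_v-z_u)=\E F\,\E F'+O\bigl(q^{-1/2}\|F\|_2\|F'\|_2\bigr).
\end{equation}
Indeed, replace the factors $\kappa$ by $1$ one at a time. When treating $u\to v$, fix all variables except $z_u$ and $z_v$. Each other factor then depends on at most one of these two, so the Fourier bound and Cauchy--Schwarz apply.

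For $J\subseteq\{1,\dots,6\}$, let $V_J$ be obtained from $V$ by replacing the factors indexed by $J$ with $\{0,1,2\}$. On $V_J$, define
\[
u\to_Jv\iff\sum_{j\notin J}\sg(u_j,v_j)>|J|,\qquad
\Pi_J(z)=\prod_{u\to_Jv}\kappa(z_v-z_u).
\]
This graph has no loops or opposite arcs. Independent labellings $\ell_j$ for $j\in J$ give a random map $\ell_J:V\to V_J$, which leaves the other coordinates alone. Define a measure $\lambda_J$ on $\F_\fp^V$ by
\[
\int F\,d\lambda_J=\E_{\ell_J}\E_{z\in\F_\fp^{V_J}}F(z\circ\ell_J)\,\Pi_J(z).
\]
It is invariant under translations and reflections and has mass $O(1)$. Applying~\eqref{eq:count} one vertex at a time shows that $\lambda_\emptyset$ has mass $1+O(q^{-1/2})$.

\begin{lemma}\label{lem:positive}
If $\eta$ is a sufficiently large constant multiple of $q^{-1/2}$, then $\sum_J\eta^{|J|}\lambda_J$ is reflection positive.
\end{lemma}

\begin{proof}
Fix a mirror $(j,I)$, a real function $F$, and a set $J$ not containing $j$. Put $J'=J\cup\{j\}$. A bijection $\iota:I\to\{0,1,2\}$ identifies the half $\{v\in V_J:v_j\in I\}$ with $V_{J'}$. Let $\Pi_+$ be the product of the factors of $\Pi_J$ inside this half. Since $\sg\ge-1$, every arc of $V_{J'}$ is an arc of this half. Hence $\Pi_+^2\ll\Pi_{J'}$ pointwise.

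For fixed $\ell_J$, let $\widetilde F(z)=F((z\circ\ell_J)|_{V_+})$, regarded as a function on $\F_\fp^{V_{J'}}$. Put
\[
\mathcal Y=\E_{\ell_J}\E_z\widetilde F(z)^2\Pi_{J'}(z).
\]
Apply~\eqref{eq:count} to the two halves of $V_J$, with the function $\widetilde F\Pi_+$ on each. The main term is a square, so $\mathcal Q_{\lambda_J}(F)\ge-O(q^{-1/2})\mathcal Y$.

In $\mathcal Q_{\lambda_{J'}}(F)$, fix $\ell_J$ and $z$. The average over $\ell_j$ has the form~\eqref{eq:strict}, with $\varphi(\iota)=\widetilde F(z)$. Thus $\mathcal Q_{\lambda_{J'}}(F)\gg\mathcal Y$. It follows that $\mathcal Q_{\lambda_J}(F)+\eta\mathcal Q_{\lambda_{J'}}(F)\ge0$. Multiply by $\eta^{|J|}$ and sum over $J$.
\end{proof}

Let $\mu'_\fp$ and $\nu'_\fp$ be the probability measures proportional to $\sum_J\eta^{|J|}\lambda_J$ and $\sum_{|J|\le2}\eta^{|J|}\lambda_J$, respectively. Let $\Delta_\fp$ be uniform measure on the constant tuples, which is reflection positive. Define
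\[
\mu_\fp=(1-q^{-1/4})\mu'_\fp+q^{-1/4}\Delta_\fp,\qquad
\nu_\fp=(1-q^{-1/4})\nu'_\fp+q^{-1/4}\Delta_\fp.
\]
The signed measure $\tau_\fp=\nu_\fp-\mu_\fp$ is translation invariant and has total variation $\delta_\fp\ll q^{-3/2}$. We note that any translation-invariant measure has uniform one-point marginals.

\begin{lemma}\label{lem:mix}
If $g:\F_\fp\to\mathbb C$ has mean zero and $F$ depends only on $(x_w)_{w\ne v}$, then
\[
\Bigl|\int g(x_v)F\,d\mu_\fp\Bigr|\ll q^{-1/8}\|g\|_2\|F\|_{L^2(\mu_\fp)}.
\]
\end{lemma}

\begin{proof}
Write $\Pi_\emptyset=\Pi'\Pi''$, where $\Pi''$ contains the arcs at $v$, and let $\varrho=\E_{x_v}\Pi''$. By~\eqref{eq:count} and duality, $\|\varrho-1\|_2\ll q^{-1/2}$. We can therefore write
\[
\mu_\fp=a1_{\varrho\ge1/2}\lambda_\emptyset+\lambda',
\]
where $a\asymp1$ and $\lambda'\ge0$ is translation invariant of mass $O(q^{-1/4})$. Cauchy--Schwarz gives the required bound on $\lambda'$. By~\eqref{eq:count}, the other part contributes $O(q^{-1/2}\|g\|_2\|F\Pi'1_{\varrho\ge1/2}\|_2)$. Finally,
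\[
\|F\Pi'1_{\varrho\ge1/2}\|_2^2\ll\E|F|^2\Pi'\varrho\ll\|F\|_{L^2(\mu_\fp)}^2.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:seminorm}]
Part (i) follows from Lemmas~\ref{lem:chess} and~\ref{lem:positive}, the identity $\E f=Z_\mu(f,1,\dots,1)$, and H\"older's inequality.

For (ii), work on the finitely many relevant primes. For a set $\mathcal P$ of them, let $\tau_{\mathcal P}$, $\Delta_{\mathcal P}$ and $\delta_{\mathcal P}$ denote products over $\mathcal P$, and let $\mu^{\mathcal P}$ be the product of the remaining $\mu_\fp$. Then
\[
\nu-\mu=\sum_{\mathcal P\ne\emptyset}\tau_{\mathcal P}\otimes\mu^{\mathcal P}.
\]
Apply Lemma~\ref{lem:chess} to $\mu^{\mathcal P}$ and then H\"older's inequality to $|\tau_{\mathcal P}|$. This gives
\[
\bigl|Z_{\tau_{\mathcal P}\otimes\mu^{\mathcal P}}((f_v))\bigr|
\le\delta_{\mathcal P}\prod_vZ_{\Delta_{\mathcal P}\otimes\mu^{\mathcal P}}(f_v)^{1/n}
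\le\prod_{\fp\in\mathcal P}\delta_\fp\Nm\fp^{1/4}\prod_v\|f_v\|_*.
\]
The last step holds because $\mu-(\prod_{\fp\in\mathcal P}\Nm\fp^{-1/4})\Delta_{\mathcal P}\otimes\mu^{\mathcal P}$ is reflection positive. Since $\sum_\fp\Nm\fp^{-5/4}$ converges, for large $q_0$ we get
\[
|Z_\nu((f_v))-Z_\mu((f_v))|\le\tfrac12\prod_v\|f_v\|_*.
\]
Together with Lemma~\ref{lem:chess}, this proves (ii).

For (iii), consider the map $g\mapsto\E_{\mu_\fp}[g(x_v)\mid(x_w)_{w\ne v}]$. It fixes constants and preserves means. By Lemma~\ref{lem:mix}, it has norm at most $q^{-1/10}$ on functions of mean zero when $q_0$ is large. The tensor product of these maps keeps different conductors orthogonal, and has norm at most $\Nm\fq^{-1/10}$ on conductor $\fq$. Cauchy--Schwarz and H\"older's inequality now give (iii).

If $u\to v$ and $|J|\le2$, then $\ell_J(u)\to_J\ell_J(v)$, because $5-|J|>|J|$. As $0\in\mathcal R_\fp$, this proves the support statement in (iv). The Fourier coefficients are $O(q^{-1/8}+\delta_\fp)$ by Lemma~\ref{lem:mix}, which suffices for large $q_0$.
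\end{proof}

\section{Bounding the moments of the lifts}
We prove Proposition~\ref{prop:lifts}. For a function $F$ on $G$, let $F_\fq$ be its component of conductor $\fq$. We use a hypercontractive inequality of the type proved by Keevash, Lifshitz, Long and Minzer~\cite{KLLM}.

\begin{lemma}\label{lem:hyper}
For each integer $m\ge1$ there is $\rho\in(0,1)$ such that every real $F$ satisfies
\[
\Bigl\|\sum_\fq\rho^{\omega(\fq)}F_\fq\Bigr\|_{2m}^{2m}
\le\sum_\fr\E_{a\bmod\fr}\Bigl(\sum_{(\fs,\fr)=1}\|F_{\fr\fs}(a,\cdot)\|_2^2\Bigr)^m.
\]
\end{lemma}

\begin{proof}
We allow $F$ to take values in a real Hilbert space, and induct on the number of primes. For vectors $x,y$ we have
\[
|x+y|^{2m}\le|x|^{2m}+2m|x|^{2m-2}\langle x,y\rangle+C_m\bigl(|x|^{2m-2}|y|^2+|y|^{2m}\bigr).
\]
So if $g$ has mean zero and $C_m\rho^2\le1$, then
\[
\E|x+\rho g|^{2m}\le\bigl(\E|x+g|^2\bigr)^m+\E|g|^{2m}.
\]
Use this in the last coordinate $\fp$, with the other coordinates fixed. For the first term, apply the inductive hypothesis with the $\fp$-coordinate absorbed into the Hilbert space. This gives the terms with $\fp\nmid\fr$. For the second, apply it to $\sum_{\fp\mid\fq}F_\fq$ for each value of the $\fp$-coordinate. This gives the terms with $\fp\mid\fr$.
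\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lifts}]
Choose a Schwartz function $\Phi_0\ge0$ with compactly supported Fourier transform and with $\Phi_0\ge1$ on $[0,1]^d$. Dilate by $T$ and translate it to our cube. If $\Nm\fa\le T^{3d/4}$, then nonzero points of $(\fa\fd)^{-1}$ have size $\gg T^{-3/4}$. By Poisson summation, this weight then gives every class modulo $\fa$ exactly the same mass, of order $T^d/\Nm\fa$.

Let $\Nm\ft\le T^{d/4}$. On a class modulo $\ft$, the characters with $|\chi|\le T^{d/4}$ and conductor prime to $\ft$ are therefore orthogonal for this weight. If $B'\subseteq B$ lies in that class, Bessel's inequality gives
\begin{equation}\label{eq:bessel}
\sum_\chi|\widehat{B'}(\chi)|^2\ll|B'|T^d/\Nm\ft\ll(T^d/\Nm\ft)^2.
\end{equation}
Taking $\ft=\OO$ proves the $L^2$ bound.

Let $g$ be either $f_{B,Q}$ or $f_{B,Q'}-f_{B,Q}$. If $g_{\fr\fs}\ne0$ with $\fr,\fs$ coprime, then M\"obius inversion gives
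\[
g_{\fr\fs}(a,\cdot)=\sum_{\ft\mid\fr}(-1)^{\omega(\fr/\ft)}\Nm\ft\,\bigl(f_{B\cap(a+\ft),Q'}\bigr)_\fs.
\]
By~\eqref{eq:bessel}, we have $\sum_\fs\|g_{\fr\fs}(a,\cdot)\|_2^2\ll4^{\omega(\fr)}T^{2d}$. Apply Lemma~\ref{lem:hyper} with $F_\fq=\rho^{-\omega(\fq)}g_\fq$, and use this estimate on $m-1$ of the $m$ factors. Since any fixed number raised to the power $\omega(\fq)$ is $O(T^\varepsilon)$, we obtain
\[
\|g\|_{2m}^{2m}\ll T^{2d(m-1)+\varepsilon}\|g\|_2^2\ll|B|T^{d(2m-1)+\varepsilon}.
\]
Parts (i) and (iii) of Proposition~\ref{prop:seminorm} finish the proof.
\end{proof}

\section{Applying the Poisson summation formula}
We next show that the local distributions $\pi_\fp$ can be imitated by signed weights on the actual values of $h$. It is essential that the saving be a power of $U^d$ which does not depend on $K$.

\begin{proposition}\label{prop:kernel}
Let $U$ be large and $1\le R\le U^{\gamma d}$. Let $\fm$ be squarefree and prime to $S$, with $\Nm\fm\le R$, and let $t\in\OO$ reduce to an element of $\mathcal R_\fp$ for each $\fp\mid\fm$. With $\pi=\bigotimes\pi_\fp$ as in Proposition~\ref{prop:seminorm}\textup{(iv)}, put
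\[
\mathcal G(z)=\sum_{\psi}\widehat\pi(\psi)\overline{\psi(z)},\qquad\widehat\pi(\psi)=\int\psi\,d\pi,
\]
where $\psi$ runs over the characters of $G$ with $|\psi|\le R$ and conductor prime to $\fm$. If $B',B''$ are subsets of one free set and $B''-B'\subseteq U\mathcal D\cap(t+\fm)$, then
\[
\Bigl|\sum_{x\in B',\,x'\in B''}\mathcal G(x'-x)\Bigr|\ll U^dR^{-\sigma}\sqrt{|B'||B''|}.
\]
\end{proposition}

\begin{proof}
Put $P=U^{1/k}$, so that $R^5\le P^{d/2^{k+2}}\le P^{d/16}$. Throughout this proof, $\fr$ denotes a squarefree ideal prime to $S$ and $\fm$ with $\Nm\fr\le R$.

Regard $\pi_\fp$ as a measure on $\OO_\fp$ which is uniform on each residue class. For $\fp\mid\fm$, replace it by uniform measure on the class of $t$. For $\fp\in S$, take uniform measure on $\fw\OO_\fp$. By Hensel's lemma, there are weights $w_\fp\ge0$ of mean one on $\OO_\fp$ such that $h$ carries $w_\fp(y)\,dy$ to $\pi_\fp$. For $\fp\notin S$ they can be taken periodic modulo $\fp$, and for $\fp\in S$ they are fixed. Define
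\[
W(y)=\prod_{\fp\in S\text{ or }\fp\mid\fm}w_\fp(y)\ \sum_{\fr}\prod_{\fp\mid\fr}\bigl(w_\fp(y)-1\bigr).
\]
This is a linear combination of indicators of residue classes to moduli $\fl$ with $\Nm\fl\ll R^2$. The absolute values of its coefficients sum to $O(R^4)$.

Fix $\Phi\in C_c^\infty(\R^d)$ equal to $1$ on $\mathcal D$. When $k$ is even, we require $s_ix_i\ge1/4$ on its support. Set
\[
\Psi(y)=\Phi\bigl(h(y)/U\bigr)\prod_{i=1}^ds_ih_i'(y_i),
\]
restricted to the region where all $y_i>0$ if $k$ is even. Then $\Psi$ is smooth, is supported in $|y|\ll P$, and satisfies $\partial^\alpha\Psi\ll_\alpha(U/P)^dP^{-|\alpha|}$. A change of variables in each coordinate gives
\begin{equation}\label{eq:integral}
\int\Psi(y)e(\eta\cdot h(y))\,dy=U^d\phi(U\eta),\qquad\phi(\eta):=\int\Phi(x)e(\eta\cdot x)\,dx.
\end{equation}

Let $m(\xi)=\prod_\fp m_\fp(\xi)$ be the integral of the character $\xi$ against $\bigotimes\pi_\fp$. Let $\Xi$ be the set of $\xi\in K$ such that $\fq(\xi)\mid\fw\fm\fr$ for some $\fr$. We compare two functions on $\OO$:
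\[
\mathcal K(x)=\sum_{\substack{y\in\OO\\h(y)=x}}W(y)\Psi(y),\qquad
\mathcal M(x)=\Phi(x/U)\sum_{\xi\in\Xi/\fd^{-1}}m(\xi)e(-\xi\cdot x).
\]
On $B''-B'$ we have $\mathcal M=\Nm(\fw\fm)\mathcal G$. On the same set $\mathcal K$ vanishes except possibly at $0$, where it is $O(R^4)=O(U^d/R)$. Write $\widehat{\mathcal K}(\theta)=\sum_x\mathcal K(x)e(\theta\cdot x)$, and similarly for $\mathcal M$. By Parseval's identity, it suffices to prove
\begin{equation}\label{eq:goal}
\widehat{\mathcal K}(\theta)-\widehat{\mathcal M}(\theta)\ll U^dR^{-\sigma}\qquad(\theta\in\R^d).
\end{equation}

Given a representation $\theta=\xi+\eta$ with $\xi\in K$, define its \emph{height} to be
\[
H=\Nm\fq(\xi)\prod_iL_i,\qquad L_i=\max(1,U|\eta_i|).
\]
Call $\theta$ \emph{major} if it has a representation with $H\le P^{d/4}$, and \emph{minor} otherwise. Such a representation is unique. Indeed, two of them would give
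\[
\frac1{\Nm\fq(\xi)\Nm\fq(\xi')}\ll\prod_i|\eta_i-\eta_i'|\ll U^{-d}\prod_iL_iL_i',
\]
and hence $U^d\ll P^{d/2}$, which is false.

With $c_K=|\operatorname{disc}K|^{-1/2}$, Poisson summation gives
\[
\widehat{\mathcal M}(\theta)=c_KU^d\sum_{\xi\in\Xi}m(\xi)\phi\bigl(U(\theta-\xi)\bigr).
\]
The set $\Xi$ consists of $O(R^3)$ cosets of $\fd^{-1}$, so the terms with $U|\theta-\xi|>P^{1/10}$ contribute $O(1)$. Any other term has height $O(R^2P^{d/10})$, which is less than $P^{d/4}$. Thus $\widehat{\mathcal M}(\theta)=O(1)$ for minor $\theta$, while for major $\theta=\xi+\eta$,
\begin{equation}\label{eq:model}
\widehat{\mathcal M}(\theta)=c_KU^d1_\Xi(\xi)m(\xi)\phi(U\eta)+O(1).
\end{equation}

\emph{Major arcs.} For each residue class modulo $\fl$ occurring in $W$, split the sum over $y$ into classes modulo $\fa=\fl\fq(\xi)$. Apply Poisson summation to $\Psi(y)e(\eta\cdot h(y))$. Integration by parts shows that its Fourier transform at $\zeta$ is
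\[
\ll_jU^d\bigl(1+\max_i|\zeta_i|P/L_i\bigr)^{-j}
\]
for every $j$. A nonzero $\zeta\in(\fa\fd)^{-1}$ satisfies
\[
\prod_i\frac{|\zeta_i|P}{L_i}\gg\frac{P^d}{R^2H}\ge P^{d/2}.
\]
So the lattice of points $(\zeta_iP/L_i)_i$ has minimum distance $\gg P^{1/2}$, and the nonzero frequencies contribute $O(1)$ in total. By~\eqref{eq:integral},
\begin{equation}\label{eq:major}
\widehat{\mathcal K}(\theta)=c_KU^d\widetilde m(\xi)\phi(U\eta)+O(1),\qquad
\widetilde m(\xi)=\int_{\widehat\OO}W(y)e(\xi\cdot h(y))\,dy.
\end{equation}

Let $\fq_1$ be the part of $\fq(\xi)$ prime to $S$ and $\fm$. Let $g_\fp$ be the average over $y\in\OO_\fp$ of the local character attached to $\xi$, evaluated at $h(y)$. Then
\[
\widetilde m(\xi)=\prod_{\fp\in S\text{ or }\fp\mid\fm}m_\fp\ \sum_{\fr\mid\fq_1}\ \prod_{\fp\mid\fr}(m_\fp-g_\fp)\prod_{\fp\mid\fq_1,\ \fp\nmid\fr}g_\fp.
\]
If $\Nm\fq_1\le R$, every squarefree divisor of $\fq_1$ occurs in the sum. In that case $\widetilde m(\xi)=m(\xi)$, and this vanishes unless $\xi\in\Xi$.

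If $\Nm\fq_1>R$, then $\xi\notin\Xi$. For $\fp^j\,\|\,\fq_1$, we have $|m_\fp|\le q^{-j/10}$, since $m_\fp=0$ when $j\ge2$. As $\fp\nmid k!a_k$, differencing $k-1$ times gives
\[
|g_\fp|^{2^{k-1}}\le\mathbb P\bigl(\fp^j\mid z_1\cdots z_{k-1}\bigr)\le(j+1)^{k-1}q^{-j}
\]
for independent uniform $z_i\in\OO_\fp$. Therefore
\[
|\widetilde m(\xi)|\le\prod_{\fp^j\|\fq_1}(2j+3)\Nm\fp^{-2\sigma j}\ll R^{-\sigma}.
\]
In both cases,~\eqref{eq:model} and~\eqref{eq:major} give~\eqref{eq:goal}.

\emph{Minor arcs.} We use Weyl differencing over $\OO$; compare Birch~\cite{Birch}. Fix an integral basis $b_1,\dots,b_d$. Choose a box $\mathcal B\subseteq\OO$ in these coordinates, of side $\asymp P$, containing the points of $\OO$ in the support of $\Psi$. Expanding $\Psi$ and the congruence conditions into linear phases, we find
\[
|\widehat{\mathcal K}(\theta)|\ll R^4U^d\sup_{\zeta\in\R^d}|\Sigma(\zeta)|,\qquad
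\Sigma(\zeta)=P^{-d}\sum_{y\in\mathcal B}e\bigl(\theta\cdot h(y)+\zeta\cdot y\bigr).
\]
Differencing $k-1$ times gives
\[
|\Sigma|^{2^{k-1}}\ll P^{-kd}\sum_{|z_1|,\dots,|z_{k-1}|\ll P}\ \prod_{j=1}^d\min\bigl(P,\|\theta\cdot(zb_j)\|_{\R/\Z}^{-1}\bigr),
\qquad z=k!a_kz_1\cdots z_{k-1}.
\]
The terms with $z=0$ contribute $O(P^{-d})$. Each nonzero $z$ occurs $O(P^\varepsilon)$ times. This follows from the divisor bound for ideals and Dirichlet's unit theorem, by which an ideal has $O((\log P)^{d-1})$ generators of size $O(P)$.

Divide $(\R/\Z)^d$ into cubes of side $\asymp1/P$, and subtract values of $z$ whose vectors $(\theta\cdot(zb_j))_j$ fall in the same cube. We get
\[
|\Sigma|^{2^{k-1}}\ll P^{-d}+P^{-(k-1)d+\varepsilon}\mathcal N,
\]
where, for a suitable constant $C'$,
\[
\mathcal N=\#\bigl\{(z,w)\in\OO\times\fd^{-1}:|z|\le C'P^{k-1},\ |\theta z-w|\le C'/P\bigr\}.
\]

The points $(z,\theta z-w)$ form a lattice of fixed covolume in $\R^{2d}$. Suppose that two of the counted pairs are linearly independent over $K$. Multiplying them by the $b_j$ gives $2d$ independent lattice vectors in a bounded dilate of the box defining $\mathcal N$. Then $\mathcal N$ is at most a constant times the volume of that box, so $\mathcal N\ll P^{(k-2)d}$.

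Otherwise, since $z=0$ forces $w=0$, there is $\xi\in K$ such that $w=\xi z$ for all the counted pairs. With $\eta=\theta-\xi$, we have $z\in\fq(\xi)$ and $|z_i|\ll P^{k-1}/L_i$. Hence $\mathcal N\ll1+P^{(k-1)d}/H$, where $H>P^{d/4}$ because $\theta$ is minor.

In either case $\mathcal N\ll P^{(k-1)d-d/4}$, and so $\Sigma\ll P^{-d/2^{k+2}}\le R^{-5}$. Thus $\widehat{\mathcal K}(\theta)\ll U^d/R$, which completes the proof of~\eqref{eq:goal}.
\end{proof}

\section{Finishing the argument}
It remains to reduce the $n$-linear form $Z_\nu$ to the bilinear form of Proposition~\ref{prop:kernel}.

\begin{proof}[Proof of Proposition~\ref{prop:cancel}]
Put $R=T^{\gamma d/2}=Q^{4n/\sigma}$, so that $R\le U^{\gamma d}$ and $R^2\le T^{d/4}$. Replace the functions at $u$ and $v$ by
\[
f=f_{B_u,R^2},\qquad f'=f_{B_v,R^2}.
\]
By Propositions~\ref{prop:seminorm}(ii) and~\ref{prop:lifts}, this changes $Z_\nu$ by $O(Q^{-1/(10n)}|B|T^{d(n-1)+\varepsilon})$, which is acceptable.

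Expand the other $n-2$ functions into characters. Each has $O(Q^2)$ terms, with coefficients $O(T^d)$. Fix one character for each function, and let $\fm$ be the least common multiple of their conductors. Then $\Nm\fm\le Q^n\le R$.

Now condition on all coordinates at the primes dividing $\fm$. The chosen characters become constants of modulus one. The variables $x_u$ and $x_v$ take values $a$ and $b$ modulo $\fm$, with $b-a\in\mathcal R_\fp$ for all $\fp\mid\fm$. At the remaining primes, $x_u$ is uniform and $x_v-x_u$ is independent of it, with law $\pi$. So we must bound
\[
\mathcal I=\sum_\psi\overline{\alpha(\psi)}\,\alpha'(\psi)\,\widehat\pi(\psi),
\]
where $\alpha$ and $\alpha'$ are the Fourier coefficients of $f(a,\cdot)$ and $f'(b,\cdot)$.

By Propositions~\ref{prop:seminorm}(iv) and~\ref{prop:lifts}, the terms with $|\psi|>R$ contribute at most
\[
R^{-1/10}\|f(a,\cdot)\|_2\|f'(b,\cdot)\|_2\le R^{-1/10}\Nm\fm\,\|f\|_2\|f'\|_2\ll R^{-1/10}\Nm\fm\,|B|T^d.
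\]
If $|\psi|\le R$, then the product of $\psi$ with any character modulo $\fm$ lies below the cutoff $R^2$. Hence
\[
\alpha(\psi)=\Nm\fm\,\widehat{B'}(\psi),\qquad\alpha'(\psi)=\Nm\fm\,\widehat{B''}(\psi),
\]
where $B'=B_u\cap(a+\fm)$ and $B''=B_v\cap(b+\fm)$. These terms sum to
\[
(\Nm\fm)^2\sum_{x\in B',\,x'\in B''}\mathcal G(x'-x).
\]
Proposition~\ref{prop:kernel}, with $t=b-a$, therefore gives
\[
\mathcal I\ll Q^{2n}R^{-\sigma}|B|T^d=Q^{-2n}|B|T^d.
\]
Summing over the characters costs a factor $O((Q^2T^d)^{n-2})$. The total is $O(Q^{-4}|B|T^{d(n-1)})$, which proves the proposition.
\end{proof}

\appendix
\section{Proof of the lower bound}
This is the trace-zero construction of Pohoata~\cite{Poh}, twisted by the signs $s_i$.

\begin{proof}[Proof of Proposition~\ref{prop:lower}]
Choose $b\in\OO$ with $s_ib_i>0$ for every $i$, where $b_i$ is the $i$th conjugate of $b$. Each $b_ih_i$ has even degree and positive leading coefficient. So
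\[
\Tr(bh(y))=\sum_ib_ih_i(y_i)\to\infty\qquad\text{as }|y|\to\infty,
\]
and only finitely many $y\in\OO$ satisfy $\Tr(bh(y))=0$. Take a positive integer $L$ dividing none of the corresponding nonzero values $h(y)$. The group
\[
\{x\in L\OO:\Tr(bx)=0\}
\]
then contains no nonzero value of $h$. It is a lattice of rank $d-1$, so it has $\gg N^{d-1}$ points in $[-N,N]^d$.
\end{proof}

\begin{thebibliography}{FLMMR26}
\bibitem[BR16]{BR} V. Bergelson and D. Robertson, \emph{Polynomial multiple recurrence over rings of integers}, Ergodic Theory Dynam. Systems \textbf{36} (2016); arXiv:1409.7569.
\bibitem[Bir61]{Birch} B. J. Birch, \emph{Waring's problem in algebraic number fields}, Proc. Cambridge Philos. Soc. \textbf{57} (1961), 449--459.
\bibitem[CL17]{CL} D. Conlon and J. Lee, \emph{Finite reflection groups and graph norms}, Adv. Math. \textbf{315} (2017), 130--165.
\bibitem[FL26]{FL} S. Fan and A. Lott, \emph{The optimal van der Corput property for squares}, arXiv:2610.07765.
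\bibitem[FLMMR26]{Cubes} S. Fan, A. Lott, \'A. Magyar, M. Matolcsi and I. Z. Ruzsa, \emph{On the van der Corput property for cubes}, arXiv:2611.05267.
\bibitem[FILS78]{FILS} J. Fr\"ohlich, R. Israel, E. H. Lieb and B. Simon, \emph{Phase transitions and reflection positivity.~I}, Comm. Math. Phys. \textbf{62} (1978), 1--34.
\bibitem[Fur77]{Fur} H. Furstenberg, \emph{Ergodic behavior of diagonal measures and a theorem of Szemer\'edi on arithmetic progressions}, J. Analyse Math. \textbf{31} (1977), 204--256.
\bibitem[GS24]{GS} B. Green and M. Sawhney, \emph{New bounds for the Furstenberg--S\'ark\"ozy theorem}, arXiv:2411.17448.
\bibitem[KLLM21]{KLLM} P. Keevash, N. Lifshitz, E. Long and D. Minzer, \emph{Global hypercontractivity and its applications}, arXiv:2103.04604.
\bibitem[Kra26]{Kra} D. Krachun, \emph{Square-difference-free sets beyond the three-quarter barrier}, arXiv:2608.01325.
\bibitem[Ope26a]{OA1} OpenAI, \emph{A power saving for square-difference-free sets}, preprint, 24 September 2026, \url{https://github.com/openai/math}.
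\bibitem[Ope26b]{OA2} OpenAI, \emph{A power saving for intersective polynomial differences with an exponent depending only on the degree}, preprint, 5 October 2026, \url{https://github.com/openai/math}.
\bibitem[PS25]{PS} D. R. Pandey and J. P. Saha, \emph{Furstenberg--S\'ark\"ozy theorem over number fields}, arXiv:2508.18990.
\bibitem[Poh26]{Poh} C. Pohoata, \emph{The sharp exponent for the minimal distance problem}, arXiv:2607.20422.
\bibitem[S\'ar78]{Sar} A. S\'ark\"ozy, \emph{On difference sets of sequences of integers.~I}, Acta Math. Acad. Sci. Hungar. \textbf{31} (1978), 125--149.
\bibitem[Wei48]{Weil} A. Weil, \emph{On some exponential sums}, Proc. Nat. Acad. Sci. U.S.A. \textbf{34} (1948), 204--207.
\end{thebibliography}
\end{document}
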